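\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[all]{xy}
\usepackage{hyperref}

\title{A reciprocity law for flat bundles and almost complex structures on locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}[subsection]
\newtheorem{LEMMA}[THM]{Lemma}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newtheoremstyle{bare}{}{}{\normalfont}{}{\bfseries}{.}{.5em}{\thmnumber{#2}}
\theoremstyle{bare}
\newtheorem{PAR}[THM]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gog}{\mathfrak{g}}
\newcommand{\gok}{\mathfrak{k}}
\newcommand{\gos}{\mathfrak{s}}
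\newcommand{\gop}{\mathfrak{p}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\maketitle

\section*{Abstract}

We show that every symmetric space of non-compact type has compact quotients whose tangent bundle is stably quaternionic, and we give a necessary and sufficient condition for these quotients to have an almost complex finite cover. In particular, quaternionic hyperbolic space has compact almost complex quotients in every dimension, in contrast to its compact dual. The proof combines a reciprocity law for \'etale characteristic classes of flat bundles with Hirzebruch's proportionality principle.

\tableofcontents

\section{Introduction}

Let $X=G/K$ be a symmetric space of non-compact type. A {\bf compact form} of $X$ is a manifold $M=\Gamma\backslash X$, where $\Gamma\subset G$ is a torsion-free cocompact lattice. Its tangent bundle is associated with the isotropy representation of $K$, and so is the tangent bundle of the compact dual $X^\vee$. One therefore expects the two bundles to have similar properties.

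Hirzebruch \cite{Hir58} made this precise for characteristic numbers: those of $M$ and of $X^\vee$ differ by a common non-zero factor (see \cite{KO90} for non-Hermitian $X$). Deligne and Sullivan \cite{DS75} proved that a flat complex vector bundle on a finite complex becomes trivial on a finite cover. Sullivan \cite{Sul79} deduced that compact real hyperbolic manifolds have stably parallelizable finite covers, and Okun \cite{Oku01} that, for any $X$, a finite cover of $M$ admits a tangential map to $X^\vee$. Hence $M$ has a stably complex finite cover whenever $X^\vee$ is stably complex.

Outside the Hermitian case, however, $X^\vee$ is seldom stably complex. Neither the Cayley plane \cite{BH58} nor the quaternionic projective spaces \cite{Mas62} are almost complex. Gauduchon, Moroianu and Semmelmann \cite{GMS11} showed that an irreducible inner symmetric space of compact type and of dimension divisible by four is not even stably complex, unless it is Hermitian or a sphere. They proved the same for compact quaternion-K\"ahler manifolds of positive scalar curvature and dimension at least eight, other than the complex Grassmannians.

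This leaves open the dual problem: {\em which non-Hermitian $X$ have a stably complex, or an almost complex, compact form?} Its first instance is quaternionic hyperbolic space, whose compact forms are the basic compact quaternion-K\"ahler manifolds of negative scalar curvature. The obstruction of \cite{GMS11} is the parity of an index and disappears in covers of even degree. In small dimensions one can go through the remaining obstructions one at a time, cf.\ \cite{Hea70}. In general one has to kill a class of order two in $KO^{-1}(M)$, and there is no formal reason why a finite cover should do so. Indeed, the theorem of Deligne and Sullivan fails for real bundles \cite{Mil79}, cf.\ also \cite{Del78}.

In this article we solve the stable problem for all $X$ and reduce the unstable one to a question about Betti numbers. We obtain (Corollary~\ref{CORMAIN}):
\begin{itemize}
\item a stably complex, and even stably quaternionic, compact form of every $X$;
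\item a compact form with a contact structure, if $\dim X$ is odd;
\item an almost complex compact form, if $\dim X$ is even and not divisible by $8$, or if $\dim X$ is even and $\rk G\neq\rk K$;
\item an almost complex compact form of quaternionic hyperbolic space in every dimension.
\end{itemize}
The almost complex structures need not be compatible with the metric, and nothing is claimed about their integrability.

The lattices are the arithmetic ones constructed by Borel \cite{Bor63}. Such a compact form is {\bf defined over} a totally real number field $F\subset\R$ (Definition~\ref{DEFFORM}), and every $F\neq\Q$ occurs. What matters is to take $F$ sufficiently large. For a closed oriented manifold $Z$ consider the Pontryagin number
\begin{equation}\label{eqnu}
\nu(Z):=\big\langle (1-p_1+p_2-p_3+\cdots)^{1/2},[Z]\big\rangle .
\end{equation}
Our main result reads:

\vspace{0.3cm}

{\bf Theorem \ref{THMMAIN}.} {\em For every $X$ there is a totally real number field $F_X\subset\R$ such that the following holds for each compact form $M$ of $X$ which is defined over a field containing $F_X$.
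\begin{enumerate}
\item Some finite cover of $M$ is stably quaternionic.
\item If $\dim X$ is even, then some finite cover of $M$ is almost complex if and only if one of the following conditions holds:
\begin{enumerate}[(a)]
\item $\dim X$ is not divisible by $8$;
\item $|\nu(X^\vee)|=\chi(X^\vee)$;
\item some finite cover of $M$ has non-zero rational cohomology in a degree congruent to $2$ modulo $4$.
\end{enumerate}
\end{enumerate}}

\vspace{0.3cm}

{\bf Example 1.} Let $X$ be quaternionic hyperbolic space of real dimension $4m$. For odd $m$ condition (a) holds. The total Pontryagin class of $X^\vee$ is $(1+u)^{2m+2}(1+4u)^{-1}$, where $u$ generates $H^4$ \cite{BH58}. For $m=2$ this gives $|\nu|=3=\chi$, which is (b). For $m=4$ it gives $|\nu|=15$ and $\chi=5$. For all even $m\ge4$ condition (c) is supplied by a theorem of Li \cite{Li92} on second Betti numbers.

\vspace{0.3cm}

{\bf Example 2.} Let $X$ be the Cayley hyperbolic plane. The total Pontryagin class of $X^\vee$ is $1+6u+39u^2$, where $u$ generates $H^8$ \cite{BH58}, so that $|\nu|=15$ and $\chi=3$. A compact form as in the theorem thus has a stably complex finite cover. It has an almost complex one precisely if $b_2$ or $b_6$ is non-zero for some finite cover. We do not know whether this happens.

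\vspace{0.3cm}

Thus two points are not settled here. We do not decide condition (c) for every inner $X$ of dimension divisible by $8$. We also do not decide whether the hypothesis $F\supset F_X$ can be dropped.

Let us sketch the argument. The bundle $TM$ is the negative part $V^-$ of a flat bundle $V=V^+\oplus V^-$ of quadratic spaces defined over $F$. We regard $V$ as a bundle on $M\times\spec F$ and take its characteristic class $z$ in a generalized \'etale cohomology theory with finite coefficients. At the real place $F\subset\R$ the scheme $\spec\R$ looks like $\RP^\infty$, and $z$ becomes the class of $V^+\oplus (V^-\otimes\epsilon)$ in real $K$-theory modulo $4$, where $\epsilon$ is the tautological line bundle. The field $F_X$ is a totally real field over which this characteristic class is defined (Proposition~\ref{PROPDESCENT}). At any finite place $z$ dies on a congruence cover. The reciprocity law for the Brauer group of $F$ then forces the real component of $z$ to vanish on $M'\times\RP^2$ for a finite cover $M'$ (Proposition~\ref{PROPREC} and Theorem~\ref{THMFLAT}). This vanishing makes $V^-$ stably quaternionic. Finally, the top Chern class has to be made equal to the Euler class, and here proportionality enters.

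Several ingredients have precedents. The use of \'etale topology to trivialize flat bundles goes back to \cite{DS75}. Deligne \cite{Del96} constructed metaplectic extensions, together with their product formula, from a class of degree four in the \'etale cohomology of a classifying space. Proposition~\ref{PROPREC} extends that mechanism to generalized cohomology theories; a related product formula in stable homotopy theory is due to Clausen \cite{Cla11}. Lemma~\ref{LEMMALOCAL} is a variant of an argument of Suslin \cite{Sus84}. Proposition~\ref{PROPDESCENT} rests on a cohomological form of the theorem of Fried, Haran and V\"olklein \cite{FHV93} on the field of totally real numbers.

\section*{Notation}

Finite complexes called $M$, and their finite covers, are connected. We write $r$ for realification and $c$ for complexification in $K$-theory, $b\in K^{-2}(\mathrm{pt})$ for the Bott class, $\eta\in KO^{-1}(\mathrm{pt})$ for the generator, and $\epsilon$ for the tautological line bundle on $\RP^\infty$ or $\RP^2$. A real vector bundle is {\bf stably complex}, resp.\ {\bf stably quaternionic}, if its sum with some trivial real bundle underlies a complex, resp.\ quaternionic, vector bundle. For a manifold these terms refer to the tangent bundle. The field $\Qbar$ is a subfield of $\C$.

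\section{\'Etale characteristic classes}

\subsection{Coefficients in a spectrum}

\begin{PAR}
We call a spectrum $T$ {\bf $2$-finite} if $\bigoplus_i\pi_iT$ is a finite $2$-group. Such a spectrum is a finite iterated extension of shifts of the Eilenberg-MacLane spectrum $H\F_2$.

For a scheme $Y$ let $T(Y)$ be the spectrum of global sections of the constant \'etale sheaf with value $T$, cf.\ \cite{Tho85}. For a simplicial scheme we take the homotopy limit over the simplicial degrees. For a space $Z$ let $T(Z)=\Map(Z,T)$ be the function spectrum. In all cases we put $T^0(-):=\pi_0T(-)$, and we write $T(R)$ for $T(\spec R)$. For a space $Z$ and a scheme $Y$ we set
\[ T^0(Z\times Y):=\pi_0\Map(Z,T(Y)). \]
If $Z$ is a finite complex, then $A:=T(Z)$ is again $2$-finite and $T^0(Z\times Y)=A^0(Y)$.
\end{PAR}

\begin{PAR}\label{PROPERTIES}
We will use three properties.
\begin{itemize}
\item[(C)] The functor $R\mapsto T(R)$ commutes with filtered colimits of rings, and of cosimplicial rings.
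\item[(H)] If $R$ is a henselian local ring with residue field $k$, then $T(R)\simeq T(k)$.
\item[(B)] Let $Y$ be a simplicial scheme which in each degree is locally of finite type over $\R$. There are natural and compatible equivalences
\[ T(Y_\C)\simeq T(|Y(\C)|),\qquad T(Y)\simeq T(|Y(\C)|_{h\Z/2}), \]
where the homotopy orbits are formed with respect to complex conjugation. The first one holds for $Y$ over $\C$ as well. Moreover $T(Y)\simeq T(Y_\C)$ for $Y$ over $\Qbar$.
\end{itemize}
Each of them says that a natural map, exact in $T$, is an equivalence. It is therefore enough to know them for $T=H\F_2$, where they are standard theorems on \'etale cohomology \cite[Exp.~VII, VIII, XVI]{SGA4}, \cite{Cox79}. The simplicial versions follow from the first quadrant spectral sequence of a simplicial scheme. In particular $T(\R)\simeq T(\RP^\infty)$.
\end{PAR}

For a $2$-finite spectrum $A$ let $\Fil^s\subset A^0(Y)$ be the image of $(\tau_{\ge s}A)^0(Y)$. We have $\Fil^0=A^0(Y)$.

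\begin{LEMMA}\label{LEMMAFIL}
Let $Y$ be a connected scheme. For $s=0,1,2$ there are homomorphisms
\[ e_s:\Fil^s\rightarrow H^s(Y,\pi_sA) \]
with kernel $\Fil^{s+1}$, natural in $Y$ and in $A$. The map $e_0$ is the restriction to any geometric point.
\end{LEMMA}
\begin{proof}
The kernel of $(\tau_{\ge s}A)^0(Y)\to A^0(Y)$ is the cokernel of
\[ \pi_1 A(Y)\rightarrow \pi_1(\tau_{<s}A)(Y). \]
The target is zero for $s\le1$. For $s=2$ it is $H^0(Y,\pi_1A)=\pi_1A$, and the constant sections map onto it. Hence $\Fil^s=(\tau_{\ge s}A)^0(Y)$ for $s\le2$, and $e_s$ is induced by $\tau_{\ge s}A\to\Sigma^sH\pi_sA$.
\end{proof}

\subsection{Flat bundles}

\begin{PAR}
Let $H$ be a linear algebraic group over a field $k$ and let $BH$ be the simplicial scheme $[j]\mapsto H^j$. A class $\tau\in T^0(BH)$ is {\bf reduced} if it vanishes on the base point $\spec k\to BH$. Any class becomes reduced after subtracting the pull-back of its restriction to the base point.

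Let $M$ be a finite complex with fundamental group $\Gamma$. A homomorphism $\rho:\Gamma\to H(k)$ defines a morphism of simplicial schemes $B\Gamma\times\spec k\to BH$. Composing with $M\to B\Gamma$ we get a class
\[ \rho^*\tau\in T^0(M\times\spec k). \]
It is compatible with finite covers of $M$ and with extensions of $k$. For $k=\R$ it is, by (B), the pull-back of $\tau$ along the map
\begin{equation}\label{eqreal}
M\times\RP^\infty\rightarrow BH(\R)\times\RP^\infty\rightarrow BH(\C)_{h\Z/2}=B\big(H(\C)\rtimes\Z/2\big).
\end{equation}
\end{PAR}

\begin{DEF}
Let $F$ be a number field. A homomorphism $\rho:\Gamma\to H(F)$ is {\bf bounded} if its image is relatively compact in $H(F_\gop)$ for every finite place $\gop$.
\end{DEF}

This is the case if $\Gamma$ preserves an $\OO_F$-lattice in a faithful representation of $H$.

\subsection{The split orthogonal group}\label{SECTORTH}

\begin{PAR}\label{PARW}
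In this subsection $H$ is the orthogonal group over $\Q$ of the form
\[ h=x_1^2+\dots+x_N^2-y_1^2-\dots-y_N^2. \]
The form $h$ is positive definite on the real subspace $W=\R^N\oplus i\R^N$ of $\C^{2N}$, and $O(W)$ is a maximal compact subgroup of $H(\C)$. Complex conjugation preserves $W$ and acts on it by the element $\sigma=(1,-1)$ of $O(W)$. Hence $W$ is a representation of $O(W)\rtimes\Z/2$, and $(g,j)\mapsto(g\sigma^j,j)$ identifies this group with $O(W)\times\Z/2$. We obtain
\[ BH(\C)_{h\Z/2}\simeq BO(W)\times\RP^\infty, \]
with $BH(\C)$ corresponding to the first factor. Consequently
\begin{equation}\label{eqsurj}
T^0(BH_\R)\rightarrow T^0(BH_\C)\quad\text{is surjective for every $2$-finite $T$.}
\end{equation}

Let $\mathcal{W}$ be the real vector bundle on $BH(\C)_{h\Z/2}$ associated with $W$. The flat bundle on $M$ given by a homomorphism $\Gamma\to H(\R)$ is the orthogonal sum of a positive and a negative subbundle $V^+$ and $V^-$, unique up to isomorphism. Restricting $W$ to the maximal compact subgroup $O(N)\times O(N)\times\Z/2$ of $H(\R)\times\Z/2$ shows that the pull-back of $\mathcal{W}$ along (\ref{eqreal}) is
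\begin{equation}\label{eqpullback}
V^+\oplus(V^-\otimes\epsilon).
\end{equation}
\end{PAR}

Every class on $BH_\R$ is defined over some real number field. We will need a {\em totally} real one. Let $L\subset\R$ be the field of all totally real algebraic numbers.

\begin{LEMMA}\label{LEMMAL}
The map $H^s(L,\F_2)\to H^s(L\otimes_\Q\R,\F_2)$ is bijective for all $s\ge1$.
\end{LEMMA}
\begin{proof}
It is the colimit, over the number fields $F\subset L$, of the maps
\[ H^s(F,\F_2)\rightarrow\bigoplus_{v\mid\infty}H^s(F_v,\F_2). \]
For $s=1$ these are surjective by weak approximation. Multiplying by powers of the class of $-1$ gives surjectivity for all $s\ge1$.

For $s\ge3$ they are injective by a theorem of Tate \cite[II.6.3]{Ser97}. For $s=1$ the kernel consists of classes of totally positive elements, and these are squares in $L$. For $s=2$ an element of the kernel is a Brauer class killed by $2$ which is non-split only at a finite set of finite places. Choose a totally positive $a\in F$ which is a non-square at each of them. The class then splits over $F(\sqrt a)\subset L$, because it does so everywhere locally.
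\end{proof}

\begin{PROP}\label{PROPDESCENT}
Let $T$ be $2$-finite and let $w\in T^0(BH_\R)$ be reduced. There are a totally real number field $F_0\subset\R$ and a reduced class $\tau\in T^0(BH_{F_0})$ whose base change to $\R$ is $w$.
\end{PROP}
\begin{proof}
Put $\Sigma=\Gal(L/\Q)$ and write $C(\Sigma,-)$ for locally constant functions on $\Sigma$, so that $L\otimes_\Q\R=C(\Sigma,\R)$. The projection $\Gal(\Qbar/\Q)\to\Sigma$ has a continuous set-theoretic section sending $1$ to $1$ \cite[I.1.2]{Ser97}. It provides the lower arrow in a commutative square of rings
\[ \xymatrix{ L\ar[r]\ar[d] & C(\Sigma,\R)\ar[d]\\ \Qbar\ar[r] & C(\Sigma,\C). } \]
We claim that $R\mapsto T(BH_R)$ transforms it into a homotopy cartesian square.

First consider the functor $R\mapsto R\Gamma(\spec R,\F_2)$. The vertical arrows induce isomorphisms on $H^0$, and the two lower rings have no higher cohomology. So Lemma~\ref{LEMMAL} says precisely that this functor yields a homotopy cartesian square.

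To prove the claim we may assume $T=H\F_2$. For each of the four rings we have $R\Gamma(BH_R,\F_2)=R\Gamma(\spec R,\mathcal{K})$, where $\mathcal{K}$ is the derived direct image of $\F_2$ along $BH_L\to\spec L$. (Base change holds because the rings are filtered colimits of finite products of fields.) The complex $\mathcal{K}$ is bounded below, and its cohomology sheaves are the finite Galois modules $H^j(BH_{\Qbar},\F_2)$. By (\ref{eqsurj}) complex conjugation acts trivially on them. Since $H$ is defined over $\Q$, so does the closed normal subgroup of $\Gal(\Qbar/\Q)$ generated by complex conjugation, which is $\Gal(\Qbar/L)$. The cohomology sheaves of $\mathcal{K}$ are therefore constant, and the claim follows from the previous paragraph.

By the claim and (C), the sequence
\[ T^0(BH_L)\rightarrow C\big(\Sigma,T^0(BH_\R)\big)\oplus T^0(BH_{\Qbar})\rightarrow C\big(\Sigma,T^0(BH_\C)\big) \]
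is exact. Let $\overline{w}\in T^0(BH_{\Qbar})=T^0(BH_\C)$ be the restriction of $w$. Its image on the right is a locally constant function with value $\overline{w}$ at $1\in\Sigma$. By (\ref{eqsurj}) this function lifts to a locally constant function $\Sigma\to T^0(BH_\R)$ with value $w$ at $1$. Thus $w$ comes from $BH_L$ and, by (C), from $BH_{F_0}$ for a number field $F_0\subset L$. Making this class reduced does not change its base change to $\R$.
\end{proof}

\section{Reciprocity}

Throughout this section $T$ is a $2$-finite spectrum and $M$ is a finite complex with fundamental group $\Gamma$.

\subsection{Finite places}

\begin{LEMMA}\label{LEMMALOCAL}
Let $H$ be a linear algebraic group over a finite extension $k$ of $\Q_p$, where $p=2$ is allowed, and let $\tau\in T^0(BH)$ be reduced. There is an open subgroup $U\subset H(k)$ such that $\rho^*\tau=0$ for every $M$ and every $\rho:\Gamma\to H(k)$ with image in $U$.
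\end{LEMMA}
\begin{proof}
For a compact open subgroup $U$ let $R_U^j$ be the ring of continuous functions $U^j\to k$. These form a cosimplicial ring $R_U^\bullet$. If $\rho$ has image in $U$, then its classifying morphism factors as
\[ B\Gamma\times\spec k\rightarrow\spec R_U^\bullet\rightarrow BH. \]
The colimit $R^j$ of the $R_U^j$ over all $U$ is the ring of germs of continuous functions at the identity of $H(k)^j$. It is local with residue field $k$. It is henselian, because a simple root of a monic polynomial over $k$ extends to a continuous function of the coefficients nearby. By (H) the base point induces an equivalence $T(\spec R^\bullet)\simeq T(k)$. Hence $\tau$ vanishes on $\spec R^\bullet$ and, by (C), on some $\spec R^\bullet_U$.
\end{proof}

A first consequence is a version with finite coefficients of the theorem of Deligne and Sullivan.

\begin{COR}\label{CORDS}
Let $H$ be a linear algebraic group over a number field $F$, let $\rho:\Gamma\to H(F)$ be bounded, and fix an embedding $F\hookrightarrow\C$. If $w\in T^0(BH(\C))$ vanishes on the base point, then its pull-back to $M$ vanishes on a finite cover.
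\end{COR}
\begin{proof}
By (B) and (C) the class $w$ comes from a reduced class $\tau\in T^0(BH_E)$ for a finite extension $E\subset\C$ of $F$. The pull-back of $w$ is the restriction of $\rho^*\tau\in T^0(M\times\spec E)$ to a geometric point of $\spec E$, that is, $e_0(\rho^*\tau)$. By naturality, $e_0$ can be computed over the completion of $E$ at any finite place. Take $U$ as in Lemma~\ref{LEMMALOCAL} for this completion. Since $\rho$ is bounded, $\rho^{-1}(U)$ has finite index in $\Gamma$, and it defines the required cover.
\end{proof}

\subsection{The sum over the real places}

\begin{PROP}\label{PROPREC}
Let $H$ be a linear algebraic group over a number field $F$, let $\tau\in T^0(BH)$ be reduced, and let $\rho:\Gamma\to H(F)$ be bounded. For a real place $v$ let $z_v\in T^0(M\times\RP^\infty)$ be the base change of $z=\rho^*\tau$ to $F_v=\R$. There is a finite cover $M'\to M$ such that
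\[ \sum_{v\text{ real}}z_v \]
vanishes on $M'\times\RP^2$.
\end{PROP}
\begin{proof}
We replace $M$ by finite covers several times. We always write $A=T(M)$ for the current $M$, so that $z\in A^0(F)$. By Lemma~\ref{LEMMALOCAL} and boundedness, we can achieve in this way that $z_\gop\in A^0(F_\gop)$ vanishes for any given finite set of finite places $\gop$.

STEP 1: By (C) the class $z$ comes from $A^0(\OO_F[1/m])$ for some integer $m>1$. This remains true, with the same $m$, on all finite covers. Pass to a cover on which $z_\gop=0$ for all $\gop\mid m$. Then $e_0(z)=0$.

STEP 2: Now $e_1(z)$ is a homomorphism $\Gal(E/F)\to\pi_1A$ for some finite abelian extension $E/F$. By Chebotarev's theorem $\Gal(E/F)$ is generated by the decomposition groups of finitely many finite places. Pass to a cover on which $z$ vanishes at these places. The new $e_1(z)$ still factors through $\Gal(E/F)$, and it vanishes on these decomposition groups. Hence it is zero, and
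\[ u:=e_2(z)\in H^2(F,\pi_2A) \]
is defined.

STEP 3: We have $u_\gop=0$ at {\em every} finite place. For $\gop\mid m$ this holds because $z_\gop=0$. For $\gop\nmid m$ the class $z_\gop$ comes from a class $\widetilde{z}\in A^0(\OO_\gop)$, where $\OO_\gop$ is the ring of integers of $F_\gop$. For constant finite coefficients the map $H^s(\OO_\gop,-)\to H^s(F_\gop,-)$ is injective if $s\le1$. Thus $\widetilde{z}\in\Fil^2$, and $u_\gop$ is the image of $e_2(\widetilde{z})\in H^2(\OO_\gop,\pi_2A)=0$.

STEP 4: Let $\phi:\pi_2A\to\Z/2$ be a homomorphism. Then $\phi_*u\in H^2(F,\Z/2)$ is a Brauer class, so the sum of its local invariants is zero. By Step 3 this means
\[ \phi_*\Big(\sum_{v\text{ real}}u_v\Big)=0\quad\text{in }H^2(\R,\Z/2). \]
Since $H^2(\R,\pi_2A)=\pi_2A/2\pi_2A$ and $\phi$ is arbitrary, we get $\sum_vu_v=0$. Therefore $\sum_vz_v$ comes from $(\tau_{\ge3}A)^0(\RP^\infty)$. As $(\tau_{\ge3}A)^0(\RP^2)=0$, the assertion follows.
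\end{proof}

\subsection{Quaternionic structures}

\begin{PAR}
For a finite complex $Z$ recall Bott's exact sequence (cf.\ \cite{Ati66})
\begin{equation}\label{eqbott}
\xymatrix{ KO^j(Z)\ar[r]^-c & K^j(Z)\ar[r]^-{r\circ b^{-1}} & KO^{j+2}(Z)\ar[r]^-\eta & KO^{j+1}(Z). }
\end{equation}
We have $rc=2$ and $r(\xi\cdot c(a))=r(\xi)\cdot a$. Under Bott periodicity the map $c:KO^{-4}(Z)\to K^{-4}(Z)$ is the forgetful map from quaternionic to complex $K$-theory.

Let $\pi:\RP^2\to S^2$ be the map which collapses $\RP^1$. The cell structure of $\RP^2$ gives an exact sequence
\begin{equation}\label{eqpuppe}
KO^{-2}(Z)\xrightarrow{\,2\,}KO^{-2}(Z)\xrightarrow{\pi^*}\widetilde{KO}(Z_+\wedge\RP^2)\rightarrow KO^{-1}(Z)\xrightarrow{\,2\,}KO^{-1}(Z).
\end{equation}
In particular the group in the middle is killed by $4$.
\end{PAR}

\begin{LEMMA}\label{LEMMAQUAT}
Let $y\in KO^0(Z)$ satisfy $y\cdot(\epsilon-1)=0$ in $\widetilde{KO}(Z_+\wedge\RP^2)$. Then $y$ underlies a virtual quaternionic bundle.
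\end{LEMMA}
\begin{proof}
Restriction to $\RP^1$ gives $y\eta=0$. By (\ref{eqbott}) we can write $y=r(\xi_0)$ with $\xi_0\in K^0(Z)$. The complexification of $\epsilon$ is the non-trivial complex line bundle on $\RP^2$, so $c(\epsilon-1)=\pi^*b$. Hence
\[ 0=y\cdot(\epsilon-1)=\pi^*r(b\,\xi_0), \]
and (\ref{eqpuppe}) shows that $r(b\,\xi_0)=2a$ for some $a\in KO^{-2}(Z)$. Put $\xi=\xi_0-b^{-1}c(a)$. Then $r(\xi)=y$ by (\ref{eqbott}), and $r(b\,\xi)=2a-rc(a)=0$. Applying (\ref{eqbott}) with $j=-4$ we see that $b^2\xi$ comes from $KO^{-4}(Z)$.
\end{proof}

\begin{THM}\label{THMFLAT}
For every $N$ there is a totally real number field $F_N\subset\R$ with the following property. Suppose given
\begin{enumerate}
\item a totally real number field $F$ with $F_N\subset F\subset\R$;
\item a non-degenerate quadratic form $q$ over $F$ in $N$ variables, which is definite at all real places other than the inclusion $v_0:F\hookrightarrow\R$;
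\item a finite complex $M$ of dimension at most $N$ and a bounded homomorphism $\rho:\Gamma\to O(q)(F)$.
\end{enumerate}
Then the negative subbundle of the flat real bundle defined by $\rho$ and $v_0$ becomes stably quaternionic on a finite cover of $M$.
\end{THM}
\begin{proof}
Let $ko/4$ be the cofibre of multiplication by $4$ on connective real $K$-theory, and let $T=\tau_{\le N+2}(ko/4)$. This spectrum is $2$-finite. If $Z$ is a finite complex of dimension at most $N+2$, then $(ko/4)^0(Z)\to T^0(Z)$ is injective. Therefore
\begin{equation}\label{eqkernel}
\ker\big(KO^0(Z)\rightarrow T^0(Z)\big)=4\,KO^0(Z).
\end{equation}
Let $H$ and $\mathcal{W}$ be as in \ref{PARW}. The virtual bundle $\mathcal{W}-N-N\epsilon$ defines a class $w\in T^0(BH_\R)$, which is reduced by (\ref{eqpullback}). Proposition~\ref{PROPDESCENT} provides a totally real field, which we take as $F_N$, and a reduced class $\tau\in T^0(BH_{F_N})$ with base change $w$.

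Now let $F$, $q$, $M$ and $\rho$ be given. The form $q\oplus(-q)$ is isomorphic to $h$ over $F$. We embed $O(q)$ into $H_F$ by letting it act trivially on the second summand. This changes the positive and negative subbundles only by trivial bundles. Put $z=\rho^*\tau\in T^0(M\times\spec F)$.

Let $v\neq v_0$ be a real place and let $K_v=O(q)(F_v)$. By (\ref{eqreal}), the restriction of $z_v$ to $M\times\RP^2$ is the pull-back of a class on $BK_v\times\RP^2$ which vanishes on $\mathrm{pt}\times\RP^2$. In other words, it is the pull-back to $M$ of a class on $BK_v$, vanishing on the base point, with coefficients in the $2$-finite spectrum $T(\RP^2)$. Since $q$ is definite at $v$, the inclusion $K_v\subset O(q)(\C)$ is a homotopy equivalence. By Corollary~\ref{CORDS} this pull-back vanishes on a finite cover.

Combining this with Proposition~\ref{PROPREC} we find a finite cover $M'$ such that $z_{v_0}$ vanishes on $M'\times\RP^2$. By (\ref{eqpullback}) and (\ref{eqkernel}) this says
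\[ (V^+-N)+(V^--N)\,\epsilon\in4\,KO^0(M'\times\RP^2). \]
The component of this element in the direct summand $\widetilde{KO}(M'_+\wedge\RP^2)$ is $(V^--N)(\epsilon-1)$. That summand is killed by $4$, so the component is zero. We conclude by Lemma~\ref{LEMMAQUAT}.
\end{proof}

\section{Almost complex structures}

\subsection{Adjusting the top Chern class}

\begin{PAR}\label{THOMAS}
Let $M$ be a closed connected oriented manifold of dimension $2n$. By a {\bf stable complex structure} we mean a class $\xi\in\widetilde{K}(M)$ with $r(\xi)=TM-2n$. By a theorem of Sutherland \cite{Sut65} and Thomas \cite{Tho67}, $M$ has an almost complex structure inducing its orientation if and only if there is such a $\xi$ with
\[ \langle c_n(\xi),[M]\rangle=\chi(M). \]

We denote by $c_\bullet(\xi)$ the total Chern class in rational cohomology. If its components $c_j(\xi)$ with odd $j$ vanish, then
\[ c_\bullet(\xi)^2=c_\bullet(\xi)\,c_\bullet(\overline{\xi})=1-p_1+p_2-\cdots, \]
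and hence $\langle c_n(\xi),[M]\rangle$ is the number $\nu(M)$ of (\ref{eqnu}). A stably quaternionic manifold has a stable complex structure of this kind, since quaternionic bundles are isomorphic to their complex conjugates.
\end{PAR}

\begin{LEMMA}\label{LEMMAEXP}
For every $n$ there is a positive integer $C$ with the following property. If $Z$ is a finite complex of dimension at most $2n$, if $a$ is odd, and if $x\in H^{2a}(Z,\Z)$, then there is $\lambda\in\widetilde{K}(Z)$ with $r(\lambda)=0$ and $c_\bullet(\lambda)=\exp(Cx)$.
\end{LEMMA}
\begin{proof}
We may assume $a\le n$. It suffices to treat each $a$ separately and to take a common multiple of the constants. By naturality we may take for $Z$ the $2n$-skeleton of a model of $K(\Z,2a)$ with finite skeleta, and for $x$ the universal class. The Chern character is a rational isomorphism, so $\ch(\zeta)=dx$ for some $\zeta\in\widetilde{K}(Z)$ and some integer $d>0$. Put $\lambda=\zeta-\overline{\zeta}$. Then $r(\lambda)=0$, and $\ch(\lambda)=2dx$ because $a$ is odd. The identity
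\[ \log c_\bullet=\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\ch_j \]
gives $c_\bullet(\lambda)=\exp\big(2d\,(a-1)!\,x\big)$.
\end{proof}

\begin{PROP}\label{PROPADJUST}
Let $M$ be a closed connected oriented stably quaternionic manifold of dimension $2n$. Assume that
\begin{enumerate}
\item every positive integer divides the degree of some finite cover of $M$;
\item there is a non-zero $y\in H^{2l}(M,\Q)$ with $l$ odd and $y^2=0$.
\end{enumerate}
Then some finite cover of $M$ is almost complex.
\end{PROP}
\begin{proof}
Let $\xi$ be a stable complex structure whose odd rational Chern classes vanish. Let $C$ be as in Lemma~\ref{LEMMAEXP} and put $D=n!\,C$. The integer
\[ \delta=\langle c_n(\xi),[M]\rangle-\chi(M) \]
is multiplied by the degree when we pass to a cover, and the second assumption persists. We may therefore assume that $CD$ divides $\delta$.

Suppose that $n$ is odd. Choose $x\in H^{2n}(M,\Z)$ with $\langle Cx,[M]\rangle=-\delta$ and let $\lambda$ be given by Lemma~\ref{LEMMAEXP}. Then $\xi+\lambda$ satisfies the criterion of \ref{THOMAS}.

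Suppose that $n$ is even. Then $a=n-l$ is odd and positive. Rescale $y$ to a primitive element of $H^{2l}(M,\Z)$ modulo torsion. By Poincar\'e duality there is $x\in H^{2a}(M,\Z)$ with $\langle xy,[M]\rangle=1$. For each $t\in\Z$, Lemma~\ref{LEMMAEXP} gives a stable complex structure $\xi_t$ with
\[ c_\bullet(\xi_t)=c_\bullet(\xi)\cdot\exp(Dx)\cdot(1+Cty). \]
As $c_a(\xi)$ and $c_l(\xi)$ vanish rationally, we find
\[ \langle c_n(\xi_t),[M]\rangle-\chi(M)=\delta+\sum_{2\le j\le n/a}\frac{D^j}{j!}\,\langle x^jc_{n-ja}(\xi),[M]\rangle+CD\,t. \]
The brackets in the sum are integers, and $D^j/j!$ is divisible by $CD$ for $2\le j\le n$. Hence the right hand side vanishes for a suitable $t$.
\end{proof}

\subsection{Compact forms}

\begin{PAR}
Let $X=G/K$ be a symmetric space of non-compact type, with $G$ the identity component of its isometry group. Let $\gog=\gok\oplus\gos$ be the Cartan decomposition, and let $X^\vee$ be the simply connected compact dual. The proportionality principle \cite{Hir58,KO90} states that, for a compact form $M$ of even dimension, there is $\kappa\neq0$ such that the Euler number and all Pontryagin numbers of $M$ are $\kappa$ times those of $X^\vee$, for suitable orientations. It applies in particular to $\nu$ and to the signature.

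Let $\rk$ denote the complex rank. If $\rk G\neq\rk K$, a maximal torus of the compact dual group acts on $X^\vee$ without fixed points. Then all these numbers vanish. If $\rk G=\rk K$, the rational cohomology of $X^\vee$ lies in even degrees.
\end{PAR}

\begin{DEF}\label{DEFFORM}
Let $F\subset\R$ be a totally real number field. A compact form $\Gamma\backslash X$ is {\bf defined over $F$} if there is an $F$-form $\gog_F\subset\gog$ of the Lie algebra such that
\begin{enumerate}
\item the Killing form of $\gog_F$ is definite at all real places other than $F\subset\R$;
\item $\Gamma$ preserves an $\OO_F$-lattice in $\gog_F$.
\end{enumerate}
\end{DEF}

\begin{PAR}\label{BOREL}
By \cite{Bor63} such compact forms exist for every $X$ and every totally real $F\neq\Q$. We recall the construction. There is a $\Q$-form $\gok_\Q\oplus\gos_\Q$ of $\gog$ compatible with the Cartan decomposition. Choose a positive $a\in F$ whose other conjugates are negative and put
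\[ \gog_F=F\,\gok_\Q\oplus F\sqrt{a}\,\gos_\Q. \]
The stabilizer in $G$ of an $\OO_F$-lattice in $\gog_F$ is a cocompact lattice, and it has a torsion-free subgroup of finite index.
\end{PAR}

\begin{THM}\label{THMMAIN}
For every $X$ there is a totally real number field $F_X\subset\R$ such that the following holds for each compact form $M$ of $X$ which is defined over a field containing $F_X$.
\begin{enumerate}
\item Some finite cover of $M$ is stably quaternionic.
\item If $\dim X$ is even, then some finite cover of $M$ is almost complex if and only if one of the following conditions holds:
\begin{enumerate}[(a)]
\item $\dim X$ is not divisible by $8$;
\item $|\nu(X^\vee)|=\chi(X^\vee)$;
\item some finite cover of $M$ has non-zero rational cohomology in a degree congruent to $2$ modulo $4$.
\end{enumerate}
\end{enumerate}
\end{THM}
\begin{proof}
Let $N=\dim\gog$ and let $F_X$ be the field $F_N$ of Theorem~\ref{THMFLAT}. We apply that theorem to the negative of the Killing form of $\gog_F$ and to the adjoint representation of $\Gamma$, which is bounded. The flat bundle is $(\Gamma\backslash G)\times_K\gog$ and its negative subbundle is $(\Gamma\backslash G)\times_K\gos=TM$. This proves the first assertion.

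For the second let $\dim X=2n$. We may assume that $M$ itself is stably quaternionic. The first assumption of Proposition~\ref{PROPADJUST} holds for $M$ and for all its finite covers by Lemma~\ref{LEMMADEGREE} below.

If (b) holds, proportionality gives $|\nu(M)|=|\chi(M)|$. Since $\nu$ changes sign with the orientation, we can orient $M$ such that $\nu(M)=\chi(M)$. Then $M$ is almost complex by \ref{THOMAS}. This includes the case $\rk G\neq\rk K$.

Assume (a) and $\rk G=\rk K$. If $n$ is odd, apply Proposition~\ref{PROPADJUST} to a generator $y$ of $H^{2n}(M,\Q)$. If $n\equiv2\pmod4$, Lemma~\ref{LEMMAINDEF} below gives a finite cover $M'$ with indefinite intersection form. An indefinite unimodular form represents zero \cite[Ch.~V]{Ser73}, and we apply the Proposition to an isotropic class $y\in H^n(M',\Q)$.

Assume that (c) holds and $8$ divides $2n$. A degree congruent to $2$ modulo $4$ is then different from $n$. By Poincar\'e duality a finite cover has a non-zero class $y$ in such a degree which is larger than $n$. Its square is zero, so the Proposition applies again.

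Conversely, suppose that a finite cover $M'$ is almost complex and that (c) fails. Then the odd rational Chern classes of $M'$ vanish. By \ref{THOMAS} we have $\nu(M')=\chi(M')$, and proportionality gives (b).
\end{proof}

\begin{LEMMA}\label{LEMMADEGREE}
Let $M=\Gamma\backslash X$ be a compact form defined over some $F$. Every positive integer divides the degree of a finite cover of $M$.
\end{LEMMA}
\begin{proof}
The group $\Gamma$ is an infinite subgroup of some $\mathrm{GL}_d(\Z)$. For a prime $p$ the kernels $\Gamma(p^j)$ of the reductions modulo $p^j$ have trivial intersection. The finite $p$-groups $\Gamma(p)/\Gamma(p^j)$ therefore have unbounded order. Intersect these subgroups for finitely many $p$.
\end{proof}

\begin{LEMMA}\label{LEMMAINDEF}
Assume that $\rk G=\rk K$ and that $\dim X=2n$ with $n$ even. Every compact form $M$ of $X$ has a finite cover with indefinite intersection form.
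\end{LEMMA}
\begin{proof}
Since $X^\vee$ has no odd rational cohomology, we have
\[ |\mathrm{sign}(X^\vee)|\le b_n(X^\vee)<\chi(X^\vee). \]
By proportionality $|\mathrm{sign}(M)|<|\chi(M)|$.

Choose a tower of finite Galois covers $M_i\to M$, of degrees $d_i$, whose fundamental groups have trivial intersection. The $L^2$-Betti numbers of $M$ vanish outside degree $n$ \cite{Bor85}, so the one in degree $n$ equals $|\chi(M)|$. By L\"uck's approximation theorem \cite{Lue94}, $b_n(M_i)/d_i$ converges to it. On the other hand $\mathrm{sign}(M_i)=d_i\,\mathrm{sign}(M)$. Hence $|\mathrm{sign}(M_i)|<b_n(M_i)$ for large $i$.
\end{proof}

\begin{COR}\label{CORMAIN}
Let $X=G/K$ be a symmetric space of non-compact type.
\begin{enumerate}
\item $X$ has a stably quaternionic compact form.
\item If $\dim X$ is odd, then $X$ has a compact form which carries a contact structure.
\item If $\dim X$ is even, and if $8\nmid\dim X$ or $\rk G\neq\rk K$, then $X$ has an almost complex compact form.
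\item Every quaternionic hyperbolic space has an almost complex compact form.
\end{enumerate}
\end{COR}
\begin{proof}
By \ref{BOREL} there is a compact form defined over a field containing $F_X$. Assertions 1 and 3 follow at once from Theorem~\ref{THMMAIN}.

For 2 let $M$ be a stably complex compact form of dimension $2n+1$. Its stable complex structure is represented by a complex bundle of rank $n+1$. Real bundles of rank larger than $\dim M$ are determined by their stable class, so this bundle is isomorphic to $TM\oplus\R$. Thus $M$ is almost contact. Every closed almost contact manifold has a contact structure, by the theorem of Borman, Eliashberg and Murphy \cite{BEM15}.

For 4 let $\dim X=4m$. Condition (a) holds for odd $m$. For $m=2$ the dual has Pontryagin numbers $p_1^2=4$ and $p_2=7$. Hence $\nu=(4p_2-p_1^2)/8=3=\chi$, which is (b). For even $m\ge4$ we use the theorem of Li \cite{Li92} that every cocompact arithmetic lattice in $\mathrm{Sp}(m,1)$ has a subgroup of finite index with non-zero second Betti number. This gives (c).
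\end{proof}

\end{document}
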